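\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\w}{\wedge}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

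\title[Quaternionic holonomy \& compactness]{Indefinite quaternionic holonomy and compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that \( \Sp(2n,\bC)\SL(2,\bC) \), \( n\geqslant2 \), is not the holonomy group of any compact pseudo-Riemannian manifold. In particular, Berger's list is not fully realised on compact manifolds. No completeness, homogeneity or K\"ahler hypothesis is needed. For the two indefinite real forms of this group, we show that a compact manifold of non-zero scalar curvature has no Killing fields in the pseudo-quaternionic case, and at most one, up to scale, in the para-quaternionic case.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The restricted holonomy group of a pseudo-Riemannian manifold consists of the parallel transports around contractible loops based at a point. If this group acts irreducibly and the metric is not locally symmetric, then it belongs to a short list that goes back to \cite{Berger}. Each entry of the list, in its definitive form, is the holonomy group of some metric on a small ball (see \cite{Bryant}).

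It is a much harder problem to decide which groups occur on \emph{compact} manifolds; we refer to \cite[Appendix]{Verbitsky} for this question in the wider context of torsion-free connections. In Riemannian signature every entry occurs. The group \( \Sp(n)\Sp(1) \) is realised by quaternionic projective space, and the Ricci-flat cases are covered by the work of Yau, Beauville and Joyce (cf.\ \cite{Joyce}). One may ask whether the same is true in all signatures. We show that it is not.

Three of the indefinite entries are of quaternionic type; they appear in Table~\ref{table:groups}. The local geometry of the first two is well understood (see \cite{AC,DJS}), and so are the subgroups that arise as holonomy groups when the scalar curvature is non-zero \cite{Bezvitnaya,Galaev}. The third is their common complexification
\begin{equation*}
 \Sp(2n,\bC)\SL(2,\bC)\subset\SO(4n,\bC)\subset\SO(4n,4n),
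\end{equation*}
acting on \( \bC^{2n}\otimes\bC^2\cong\bR^{8n} \). Our main result excludes this group, even as a local factor, together with all of its connected subgroups that project non-trivially to \( \mathrm{PSL}(2,\bC) \).

\begin{theorem}
\label{thm:main}
Let \( M \) be a compact pseudo-Riemannian manifold. Suppose that its restricted holonomy group preserves a non-degenerate subspace of dimension \( 8n\geqslant16 \), and acts there as a subgroup of \( \Sp(2n,\bC)\SL(2,\bC) \). Then it acts there as a subgroup of \( \Sp(2n,\bC) \).

In particular, for \( n\geqslant2 \) no compact manifold has holonomy group, or restricted holonomy group, equal to \( \Sp(2n,\bC)\SL(2,\bC) \).
\end{theorem}

To our knowledge, no entry of Berger's list was previously known to be absent from compact geometry.

\begin{table}[tp]
\centering
\begin{tabular}{lcl}
\toprule
Group & Signature & Compact, not Ricci-flat\\
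\midrule
\( \Sp(p,q)\Sp(1) \) & \( (4p,4q) \) & no Killing fields\\
\midrule
\( \Sp(2n,\bR)\SL(2,\bR) \) & \( (2n,2n) \) & at most one, up to scale\\
\midrule
\( \Sp(2n,\bC)\SL(2,\bC) \) & \( (4n,4n) \) & no examples\\
\bottomrule
\end{tabular}
\medskip
\caption{The indefinite quaternionic entries of Berger's list; here \( p,q\geqslant1 \) and \( n\geqslant2 \). The last column summarises our results on compact manifolds with holonomy contained in the given group. The groups \( \Sp(2n,\bR) \) and \( \Sp(2n,\bC) \) act on \( \bR^{2n} \) and \( \bC^{2n} \).}
\label{table:groups}
\end{table}

A metric with holonomy in \( \SO(m,\bC) \) is the real part of a holomorphic Riemannian metric. A compact K\"ahler manifold carrying such a metric is covered by a torus \cite{IKO}, and \cite{BDG} extended this statement to Fujiki's class \( \mathcal C \). Outside this class there are many more examples, starting with the compact quotients of complex Lie groups; the case of threefolds is treated in \cite{DZ}. The Hodge-theoretic argument, by which a holomorphic form representing a real class of positive degree must vanish, then breaks down. Indeed, the Iwasawa manifold has non-zero holomorphic forms that are exact.

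The other results closest to Theorem~\ref{thm:main} concern locally homogeneous spaces. The complexified Wolf spaces have no compact Clifford--Klein forms, by the criterion of \cite{Kobayashi} for the Calabi--Markus phenomenon. Cohomological obstructions for homogeneous models were developed by \cite{KO,BL,Morita}, and we borrow from these papers the strategy of proving that a volume form is exact. Since we have no transitive group at our disposal, exactness is obtained by comparing two connections on a vector bundle, as in the vanishing theorem of \cite{Bott}. The point is that a constant multiple \( P \) of the complex fundamental \( 4 \)-form is a characteristic form, and so it is cohomologous to \( \overline P \). If \( P\neq0 \), however, then \( P^n\w\overline P{}^n \) is a volume form whilst \( P^{n+1}=0 \).

This argument gives nothing for the two real forms, and we have not been able to decide whether they occur on compact manifolds. We can, however, show that an example would have almost no symmetry. Bochner's method is not available in indefinite signature; we replace it by a study of the extrema of the moment map of \cite{GL}.

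\begin{theorem}
\label{thm:killing}
Let \( M \) be a compact pseudo-Riemannian manifold of dimension \( 4n\geqslant8 \) whose scalar curvature is non-zero. If the holonomy group is contained in \( \Sp(p,q)\Sp(1) \), with \( p,q\geqslant1 \), then every Killing field on \( M \) is zero. If it is contained in \( \Sp(2n,\bR)\SL(2,\bR) \), then the space of Killing fields has dimension at most one.
\end{theorem}

\section{Quaternionic factors}
\label{sec:factors}

All manifolds are assumed to be connected and without boundary. Our conventions are \( R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]} \) and \( \Ric(X,Y)=\tr(Z\mapsto R(Z,X)Y) \).

Consider \( V=\bC^{2n}\otimes\bC^2 \), with the complex inner product \( G \) given by the product of the two symplectic forms, and set
\begin{equation*}
 Q=1\otimes\mathfrak{sl}(2,\bC)\subset\mathfrak{so}(V).
\end{equation*}
The centraliser of \( Q \) in \( \SO(V) \) is \( \Sp(2n,\bC) \). The equation \( A^2=-\ip AA \) defines a complex inner product on \( Q \), and we can choose an orthonormal basis \( J_1,J_2,J_3 \) with \( J_1J_2=J_3 \). Define a \( Q \)-valued \( 2 \)-form \( \omega \) by
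\begin{equation}
\label{eq:omega}
 \ip{\omega(X,Y)}A=G(AX,Y),\qquad A\in Q.
\end{equation}
Thus \( \omega=\sum_a\omega_a\otimes J_a \), where \( \omega_a(X,Y)=G(J_aX,Y) \). The fundamental form
\begin{equation*}
 \Omega=\omega_1^2+\omega_2^2+\omega_3^2\in\Lambda^4_{\bC}V^*
\end{equation*}
does not depend on the basis. As in the real case \cite{Kraines}, it is non-degenerate.

\begin{lemma}
\label{lem:kraines}
The form \( \Omega^n \) is a complex volume form on \( V \), and \( \Omega^{n+1}=0 \).
\end{lemma}
\begin{proof}
For a unit vector \( y\in\bR^3 \), the skew endomorphism \( \sum_ay_aJ_a \) has determinant \( 1 \), hence Pfaffian \( \pm1 \). By continuity, \( (\sum_ay_a\omega_a)^{2n} \) is a volume form that does not depend on \( y \). The mean value over the unit sphere of the polynomial \( (\sum_ay_at_a)^{2n} \) is \( (\sum_at_a^2)^n/(2n+1) \). Since the forms \( \omega_a \) commute, we may substitute them for the \( t_a \), obtaining \( \Omega^n=(2n+1)\omega_1^{2n}\neq0 \). The second assertion holds because \( \dim_{\bC}V=4n \).
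\end{proof}

The next lemma is the complex version of a standard fact \cite{Ishihara}. We include a proof, following \cite[Chapter 14]{Besse}, so as to make it clear that positivity plays no role.

\begin{lemma}
\label{lem:algebra}
Let \( n\geqslant2 \), and let \( R \) be a complex multilinear algebraic curvature tensor on \( V \) with values in \( \mathfrak{sp}(2n,\bC)\oplus Q \). Then the \( Q \)-component \( \rho \) of \( R \) equals \( \nu\omega \) for some \( \nu\in\bC \), and \( \Ric=-2(n+2)\nu G \). Moreover, if \( (e_k) \) is an orthonormal basis of \( V \), then
\begin{equation}
\label{eq:contraction}
 \sum_kR(e_k,Ae_k)=4n\nu A,\qquad A\in Q.
\end{equation}
\end{lemma}
\begin{proof}
Write \( \rho=\sum_a\rho_a\otimes J_a \). The two summands of \( \mathfrak{sp}(2n,\bC)\oplus Q \) are orthogonal for the trace form, so
\begin{equation}
\label{eq:trace}
 \tr(J_aR(X,Y))=-4n\rho_a(X,Y).
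\end{equation}
Consider the bilinear form
\begin{equation*}
 t(X,Y)=\tr(Z\mapsto J_1R(Z,X)Y)=-\sum_kG(R(e_k,X)Y,J_1e_k).
\end{equation*}
It is skew, because \( \sum_ke_k\otimes J_1e_k \) is skew and \( G(R(U,X)Y,W)=G(R(W,Y)X,U) \). The first Bianchi identity therefore gives \( \tr(J_1R(X,Y))=-2t(X,Y) \), so that \( t=2n\rho_1 \). On the other hand, from \( [J_1,R]=2\rho_2J_3-2\rho_3J_2 \) we get
\begin{equation*}
 t(X,Y)=\Ric(X,J_1Y)+2\rho_2(J_3Y,X)-2\rho_3(J_2Y,X).
\end{equation*}
Set \( b_a(X,Y)=\rho_a(X,J_aY) \). Replacing \( Y \) by \( J_1Y \), we find
\begin{equation*}
 2nb_1+2b_2+2b_3=-\Ric,
\end{equation*}
and the same holds after a cyclic permutation of the indices. As \( n\geqslant2 \), the three forms \( b_a \) are all equal to the symmetric form \( b=-\Ric/(2n+4) \). Hence \( \rho_a(X,Y)=-b(X,J_aY) \), and skew-symmetry of \( \rho_a \) shows that \( b \) is \( J_a \)-invariant.

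Now let \( \xi(Z)=Z\w J_1Z+J_2Z\w J_3Z \). The pairing of a skew endomorphism \( A \) with this bivector is
\begin{equation*}
 G(AZ,J_1Z)+G(AJ_2Z,J_3Z).
\end{equation*}
This vanishes when \( A \) lies in \( \mathfrak{sp}(2n,\bC) \) or is one of \( J_2,J_3 \), and it equals \( 2G(Z,Z) \) when \( A=J_1 \). Viewing \( R \) as a symmetric form on bivectors, we deduce that
\begin{equation*}
 R(\xi(X),\xi(Z))=2\rho_1(\xi(X))\,G(Z,Z)=4b(X,X)\,G(Z,Z).
\end{equation*}
Symmetry in \( X \) and \( Z \) forces \( b=\nu G \) for some \( \nu\in\bC \), and then \( \rho_a=\nu\omega_a \).

Finally, pair symmetry and \eqref{eq:trace} give
\begin{equation*}
 \sum_kG(R(e_k,J_ae_k)X,Y)=-\tr(J_aR(X,Y))=4n\nu\,G(J_aX,Y),
\end{equation*}
which is \eqref{eq:contraction}.
\end{proof}

We shall say that a pseudo-Riemannian manifold \( (M,g) \) has a \emph{complex quaternionic factor} \( (D,I,Q) \) of rank \( 8n \) if \( D\subset TM \) is a parallel non-degenerate subbundle, \( I \) is a parallel complex structure on \( D \), and \( Q\subset\End D \) is a parallel subbundle, such that \( (D,g,I,Q) \) is isomorphic at each point to \( (V,\re G,i,Q) \). Then \( Q \) is a complex vector bundle of rank \( 3 \), and
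\begin{equation*}
 G(X,Y)=g(X,Y)-ig(IX,Y),\qquad X,Y\in D.
\end{equation*}
Tensors on \( D \) are extended by zero to \( TM=D\oplus D^\perp \). In this way, \( \omega \) becomes a parallel \( Q \)-valued \( 2 \)-form on \( M \), and \( \Omega \) a parallel complex-valued \( 4 \)-form.

\begin{lemma}
\label{lem:linear}
Let \( (D,I,Q) \) be a complex quaternionic factor. Then the curvature tensor of \( g \) is the sum of a tensor on \( D \) and a tensor on \( D^\perp \), and the former is complex multilinear.
\end{lemma}
\begin{proof}
The operators \( R(X,Y) \) preserve \( D \) and \( D^\perp \), so pair symmetry gives \( R(D,D^\perp)=0 \). The first Bianchi identity then shows that \( R(D,D) \) annihilates \( D^\perp \), and that \( R(D^\perp,D^\perp) \) annihilates \( D \).

Take \( X,Y,Z\in D \). Since \( I \) is \( g \)-symmetric and commutes with the curvature operators, pair symmetry gives \( R(IX,Y)=R(X,IY) \). Set
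\begin{equation*}
 T(X,Y,Z)=R(IX,Y)Z-IR(X,Y)Z.
\end{equation*}
Comparing the Bianchi identities for \( (IX,Y,Z) \) and \( (X,Y,Z) \), we obtain \( T(X,Y,Z)=-T(Z,X,Y) \). Three applications of this relation yield \( T=-T \), so \( T=0 \).
\end{proof}

In summary:

\begin{proposition}
\label{prop:nu}
Let \( (D,I,Q) \) be a complex quaternionic factor of rank \( 8n\geqslant16 \). Then there is a constant \( \nu\in\bC \) such that the curvature of \( Q \) is
\begin{equation}
\label{eq:curvQ}
 F=\nu\sum_a\omega_a\otimes\ad J_a.
\end{equation}
If \( \nu\neq0 \), then \( Q_x \) is a simple ideal of the holonomy algebra \( \hol_x \), for each \( x\in M \).
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:algebra} and~\ref{lem:linear}, the equation \eqref{eq:curvQ} holds for a smooth function \( \nu \). As \( \omega \) is parallel, the Bianchi identity for \( Q \) reads \( d\nu\w\omega_a=0 \). At a point where \( d\nu\neq0 \), this would make \( \omega_1 \) divisible by a \( 1 \)-form, contradicting \( \omega_1^2\neq0 \). Hence \( \nu \) is constant.

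The curvature operators belong to \( \hol_x \). If \( \nu\neq0 \), it follows from \eqref{eq:contraction} and Lemma~\ref{lem:linear} that \( Q_x\subset\hol_x \). This subalgebra is an ideal because \( Q \) is parallel, and \( \mathfrak{sl}(2,\bC) \) is simple as a real Lie algebra.
\end{proof}

\begin{remark}
\label{rem:real}
Suppose that \( M \) has dimension \( 4n\geqslant8 \) and holonomy contained in \( \Sp(p,q)\Sp(1) \) or \( \Sp(2n,\bR)\SL(2,\bR) \). The second factor defines a parallel real subbundle \( Q\subset\End TM \) of rank \( 3 \), on which \( \ip\cdot\cdot \) has signature \( (+,+,+) \) or \( (+,-,-) \), respectively. The complexified tangent space is isomorphic to \( V \), so Lemma~\ref{lem:algebra} applies, as does the proof of Proposition~\ref{prop:nu}. We recover the known facts that \( \rho=\nu\omega \) and \( \Ric=-2(n+2)\nu g \) for a real constant \( \nu \), and that \( Q_x \) is a simple ideal of \( \hol_x \) when \( \nu\neq0 \).
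\end{remark}

\section{The obstruction in the complex case}
\label{sec:complex}

We first deal with factors that are globally defined. The following statement includes the case \( n=1 \), where \eqref{eq:curvQ} is a genuine condition.

\begin{proposition}
\label{prop:compact}
Let \( M \) be a compact manifold with a complex quaternionic factor of rank \( 8n\geqslant8 \). If \eqref{eq:curvQ} holds for a constant \( \nu \), then \( \nu=0 \).
\end{proposition}
\begin{proof}
Passing to a double cover, we may assume that \( D^\perp \) is oriented. Let \( \upsilon \) denote its metric volume form, with \( \upsilon=1 \) if \( D=TM \). The forms \( \upsilon \) and \( P=\nu^2\Omega \) are parallel, hence closed.

Taking complex traces on \( Q \), we have \( \tr(\ad J_a\ad J_b)=-8\delta_{ab} \). Consequently,
\begin{equation*}
 \tr(F\w F)=-8P.
\end{equation*}
By Chern--Weil theory, the class of this form in \( H^4(M,\bC) \) is the same for all complex linear connections on \( Q \). Choose a Hermitian metric on \( Q \) and a unitary connection. Its curvature \( F_0 \) is skew-Hermitian, so \( \tr(F_0\w F_0) \) is a real form. Therefore \( [P] \) is a real class, meaning that
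\begin{equation*}
 \overline P=P+d\gamma
\end{equation*}
for some complex-valued \( 3 \)-form \( \gamma \).

Since \( P^{n+1}=0 \) by Lemma~\ref{lem:kraines}, we find that
\begin{equation*}
\begin{split}
 |\nu|^{4n}\,\Omega^n\w\overline\Omega{}^n\w\upsilon
 &=P^n\w(P+d\gamma)\w\overline P{}^{n-1}\w\upsilon\\
 &=d\bigl(\gamma\w P^n\w\overline P{}^{n-1}\w\upsilon\bigr).
\end{split}
\end{equation*}
By the same lemma, \( \Omega^n \) is a complex volume form on \( (D,I) \). Hence \( \Omega^n\w\overline\Omega{}^n\w\upsilon \) is a real, nowhere vanishing form of top degree on \( M \). Stokes' theorem now gives \( \nu=0 \).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The hypothesis only involves the restricted holonomy group \( \Hol^0_x \), so it provides a complex quaternionic factor \( (D,I,Q) \) on the universal cover \( \tilde M \). Let \( \nu \) be the constant of Proposition~\ref{prop:nu}, and assume that \( \nu\neq0 \). We claim that the factor descends to a finite cover of \( M \).

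Identify \( T_xM \) with the tangent space of \( \tilde M \) at a point above \( x \). The full holonomy group \( \Hol_x \) of \( M \) acts on \( \hol_x \) by conjugation, and permutes its simple ideals. These ideals are finite in number, since their sum is direct. One of them is \( Q_x \), whose stabiliser therefore has finite index in \( \Hol_x \).

An element of this stabiliser preserves \( D_x \), which is spanned by the images of the elements of \( Q_x \). It also normalises the real associative algebra generated by \( Q_x \). This algebra is a copy of \( \End_{\bC}(\bC^2) \), with centre spanned by the identity of \( D_x \) and by \( I \). It follows that \( I \) is preserved up to sign.

We conclude that the subgroup of \( \Hol_x \) preserving \( (D_x,I,Q_x) \) has finite index. It contains \( \Hol^0_x \), so the surjection \( \pi_1(M,x)\to\Hol_x/\Hol_x^0 \) associates to it a finite cover of \( M \), on which parallel transport defines the factor globally. This proves the claim, and contradicts Proposition~\ref{prop:compact}.

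Thus \( \nu=0 \), and \( Q \) is a flat bundle on \( \tilde M \). This means that \( \Hol^0_x \) centralises \( Q_x \), and so it acts on \( D_x \) as a subgroup of \( \Sp(2n,\bC) \).

This completes the proof of Theorem~\ref{thm:main}.
\qed

\subsection{Holomorphic Riemannian metrics}

The entries of Berger's list that preserve a symmetric complex structure are \( \SO(m,\bC) \), \( \Sp(2n,\bC)\SL(2,\bC) \), \( \mathrm G_2^{\bC} \) and \( \Spin(7,\bC) \) (see \cite{Bryant}). In terms of complex geometry, Theorem~\ref{thm:main} therefore implies:

\begin{corollary}
Consider a holomorphic Riemannian metric on a compact complex manifold of dimension \( m \). If the metric is not locally symmetric, and its restricted holonomy group acts irreducibly on the real tangent space, then this group is \( \SO(m,\bC) \), \( \mathrm G_2^{\bC} \) or \( \Spin(7,\bC) \).
\end{corollary}

As usual, the counterpart of quaternionic K\"ahler geometry in dimension four is defined by a curvature condition.

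\begin{corollary}
On a compact complex manifold of dimension \( 4 \), every anti-self-dual Einstein holomorphic Riemannian metric is Ricci-flat.
\end{corollary}
\begin{proof}
The self-dual \( 2 \)-forms define a complex quaternionic factor with \( D=TM \) and \( n=1 \). The curvature of \( Q \) has three components, namely the self-dual Weyl tensor, the trace-free Ricci tensor and the scalar curvature. The first two vanish, so \eqref{eq:curvQ} holds with \( \nu \) a non-zero universal multiple of the complex Einstein constant. Now apply Proposition~\ref{prop:compact}.
\end{proof}

\begin{remark}
Compactness cannot be replaced by geodesic completeness, as the complexified Wolf spaces show. Nor is the Einstein condition alone responsible for the obstruction: the Killing form induces a holomorphic Einstein metric with non-zero constant on each compact quotient \( \Gamma\backslash\SL(2,\bC) \).
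\end{remark}

\section{Killing fields in the real case}
\label{sec:real}

Throughout this section, \( M \) is as in Remark~\ref{rem:real}, with \( \nu\neq0 \).

Let \( X \) be a Killing field, and write \( A=\nabla X \). The endomorphism \( A_x \) normalises \( \hol_x \) (cf.\ \cite{Kostant}); this is seen by differentiating the flow of \( X \), composed with parallel transport back along the orbit of \( x \). A derivation of a Lie algebra preserves each simple ideal, and all derivations of \( Q_x \) are inner. Consequently, there is a unique decomposition
\begin{equation*}
 A=\mu+A',
\end{equation*}
where \( \mu \) is a section of \( Q \) and \( A' \) commutes with \( Q \). Up to a constant factor, \( \mu \) is the moment map of \cite{GL}. The \( Q \)-component of the identity \( \nabla_YA=R(Y,X) \) is
\begin{equation}
\label{eq:moment}
 \nabla_Y\mu=\nu\,\omega(Y,X).
\end{equation}
In particular, \( \mu \) vanishes identically only if \( X \) does.

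\begin{lemma}
\label{lem:hessian}
Set \( f=\ip\mu\mu \). At a critical point of \( f \) where \( f\neq0 \), we have
\begin{equation}
\label{eq:hessian}
 \Hess f(Y,Z)=2\nu\,g(\mu Y,AZ).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:omega} and \eqref{eq:moment}, we have \( df(Y)=2\nu\,g(\mu Y,X) \). Since \( \mu^2=-f \), the endomorphism \( \mu \) is invertible at the given point, and so \( X \) vanishes there. Differentiating once more gives \eqref{eq:hessian}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:killing}}

We now assume that \( M \) is compact, and treat the two groups in turn.

\subsubsection{The group \( \Sp(p,q)\Sp(1) \)}
In this case \( Q \) is positive definite. If \( X\neq0 \), then \( f \) has a positive maximum, at which Lemma~\ref{lem:hessian} applies. Choose a standard basis \( J_1,J_2,J_3 \) of \( Q \) at this point, and put \( J_0=1 \). Since \( A' \) commutes with each \( J_a \), and \( \sum_{a=0}^3J_a^{-1}\mu J_a=0 \), we have
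\begin{equation*}
 \sum_{a=0}^3g(\mu J_aY,A'J_aY)=0.
\end{equation*}
It follows from \eqref{eq:hessian} that
\begin{equation*}
 0\geqslant\sum_{a=0}^3\Hess f(J_aY,J_aY)=8\nu f\,g(Y,Y)
\end{equation*}
for every tangent vector \( Y \). As \( \nu f\neq0 \) and \( g \) is indefinite, this is impossible. Hence \( X=0 \).

\subsubsection{The group \( \Sp(2n,\bR)\SL(2,\bR) \)}
We begin by showing that \( f\geqslant0 \) for every Killing field. Otherwise, \( f \) has a negative minimum. At this point \( \mu \) has the real eigenvalues \( \pm\sqrt{-f} \), and the tangent space is the sum of the corresponding eigenspaces \( T_\pm \). These are null, because \( \mu \) is skew, and they are preserved by \( A \), because \( A \) commutes with \( \mu \). By \eqref{eq:hessian}, the Hessian of \( f \) vanishes on each of \( T_+ \) and \( T_- \). Being semi-definite, it must then be zero. As \( \mu \) is invertible, \eqref{eq:hessian} gives \( A=0 \), hence \( \mu=0 \), which is a contradiction.

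Therefore, at any point \( x \), the values of all the moment maps form a linear subspace of \( Q_x \) on which \( \ip\cdot\cdot \) is non-negative. Since the signature is \( (+,-,-) \), this subspace has dimension at most one.

Let \( X_1\neq0 \) and \( X_2 \) be Killing fields, with moment maps \( \mu_1 \) and \( \mu_2 \). On a non-empty connected open set \( U \) where \( \mu_1 \) has no zeros, we can write \( \mu_2=t\mu_1 \) for a smooth function \( t \). Setting \( Z=X_2-tX_1 \), we deduce from \eqref{eq:moment} that
\begin{equation}
\label{eq:proportional}
 \nu\,\omega(Y,Z)=dt(Y)\,\mu_1.
\end{equation}
At each point of \( U \), the plane \( \mu_1^\perp\subset Q \) contains an element \( B \) which is not null, and so is invertible. Pairing \eqref{eq:proportional} with \( B \), we get \( g(BY,Z)=0 \) for all \( Y \). Thus \( Z=0 \), and \eqref{eq:proportional} shows that \( t \) is constant. The Killing field \( X_2-tX_1 \) vanishes on \( U \), hence on all of \( M \).

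This completes the proof of Theorem~\ref{thm:killing}.
\qed

\end{document}
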